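\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}

\newcommand{\kk}{\mathbf k}
\newcommand{\W}{\mathcal W}
\newcommand{\g}{\mathfrak g}

\begin{document}

\title{A combinatorial approach to the growth of Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe, up to asymptotic equivalence, all growth functions of finitely
generated Lie algebras over an arbitrary field. A nondecreasing function $f$ is
equivalent to the growth function of an infinite dimensional Lie algebra if and
only if, for some $C$ and all $m\geq n$, one has $f(Cn)-f(n)\geq n$ and
$f(m)-f(n)\leq (f(Cn)-f(n))^{Cm/n}$. It follows that the growth of every Lie
algebra is equivalent to a submultiplicative function, and that after adding
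$n^2$ it becomes the growth of an associative algebra. If constant factors are
ignored, every increasing submultiplicative function is the growth of a Lie
algebra.
\end{abstract}

\maketitle

\section{Introduction}

Which functions are growth functions of finitely generated algebras? For
associative algebras this problem has a long history. Bergman proved that there
is no growth strictly between linear and quadratic (see \cite[Ch.~2]{KL}).
Large families of functions were realised by Trofimov \cite{Tr} and by
Smoktunowicz and Bartholdi \cite{SB}. The complete answer is due to Bell and
Zelmanov \cite{BZ}. Apart from bounded and linear growth, one obtains exactly
the functions equivalent to some $F$ whose increments $F'(n)=F(n)-F(n-1)$
satisfy $F'(n)>n$ and $F'(m)\leq F'(n)^2$ for $n\leq m\leq 2n$. Greenfeld and
Zelmanov \cite{GZ} then showed that some increasing submultiplicative functions,
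even very rapid ones, do not occur.

For Lie algebras the answer has to be different, since Petrogradsky \cite{Pe}
found Lie algebras of Gelfand--Kirillov dimension strictly between $1$ and $2$.
Lie algebras of oscillating growth are constructed in \cite{GZ2}. As far as we
know, no description of all possible growth functions has been given, and it
has not been known whether some form of submultiplicativity must hold. The
difficulty is easy to see. An associative normal word may be cut anywhere, and
the pieces are normal words again. When a commutator
$[x_1,[x_2,[\ldots ,x_m]]]$ is cut, its outer part is only an operator.
Counting operators leads to the enveloping algebra, which grows like
$\exp\sqrt n$ even for a Lie algebra of linear growth \cite{Sm}.

In this paper we solve the problem for Lie algebras over any field. We call a
nondecreasing function $f$ \emph{admissible} if there is an integer $C\geq 2$
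such that
\begin{equation}\label{adm}
 n\leq f(Cn)-f(n),\qquad
 f(m)-f(n)\leq \bigl(f(Cn)-f(n)\bigr)^{Cm/n}
\end{equation}
for all $m\geq n\geq 1$. The main result, Theorem \ref{main}, says that the
admissible functions are precisely those equivalent to growth functions of
infinite dimensional finitely generated Lie algebras.

The method has a parallel in Kharchenko's work on quantum enveloping algebras
\cite{Kh1,Kh2}, which is not concerned with growth. There one orders the
commutator monomials and calls a monomial \emph{hard} if its value is not a
linear combination of lesser ones. Hardness passes from a monomial to its
parts. After \emph{crystallisation}, which replaces brackets by concatenation,
questions on bases become questions on words. For ordinary Lie algebras the
hard monomials form the basis of Shirshov \cite{Sh} and of Lalonde and Ram
\cite{LR}. We borrow the term \emph{hard}, but choose the order so that hardness
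survives the deletion of \emph{any} set of short factors. This gives a way of
cutting a long commutator into commutators.

In the second section we fix the definitions and give some examples. In the
third section we introduce hard monomials and prove the inequality
$$
 \gamma(m)-\gamma(n)\leq
 \bigl(2\gamma(3n+1)-2\gamma(n)\bigr)^{m/(n+1)}
$$
for the growth function $\gamma$ of any Lie algebra, or colour Lie superalgebra.
The heredity used there is of the kind that goes back to Macaulay \cite{Ma} for
polynomial rings.

In the fourth section we go in the opposite direction and attach a Lie algebra
to a set of words. In the fifth section we choose the words so as to obtain a
prescribed admissible function. Building words from blocks of doubling length
is a device of \cite{SB}. We combine it with a base of linear growth and with
an adjustment by one word at a time. The theorem of Bell and Zelmanov is not
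used.

The sixth section contains the main theorem and the comparison with associative
algebras. In the last section we draw consequences on submultiplicativity and
polynomial growth.

\section{Growth functions}

Let $\kk$ be an arbitrary field. Functions are nondecreasing, are defined on
the positive integers, and take positive integer values. Let $R$ be a Lie or
associative algebra with a fixed finite set of generators. Its \emph{growth
function} $\gamma_R(n)$ is the dimension of the span of all products of at most
$n$ generators.

\begin{definition}
Functions $f,g$ are \emph{equivalent}, $f\sim g$, if there is an integer $D$
such that $f(n)\leq g(Dn)$ and $g(n)\leq f(Dn)$ for all $n$. They are
\emph{coarsely equivalent} if there is $D$ such that $f(n)\leq Dg(Dn)$ and
$g(n)\leq Df(Dn)$ for all $n$.
\end{definition}

A change of generators replaces $\gamma_R$ by an equivalent function. We work
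with the finer relation $\sim$, as in \cite{BZ}. The coarse one, used in
\cite{KL}, appears only in Corollary \ref{coarse}.

The upper estimate will be proved for \emph{colour Lie superalgebras}. Such an
algebra is graded by an abelian group carrying a bicharacter $p$ with
$p_{ab}p_{ba}=1$, and its homogeneous elements satisfy
\begin{equation}\label{jac}
 [a,b]=-p_{ab}[b,a],\qquad
 [[a,b],c]=[a,[b,c]]-p_{ab}[b,[a,c]].
\end{equation}
We use no other axioms. Generators and bases are always taken homogeneous for
this grading. Lie algebras correspond to the trivial group.

By \eqref{jac}, the subalgebra generated by a set of homogeneous elements is
spanned by the right normed brackets $[h_1,[h_2,[\ldots ,h_r]]]$ in these
elements. Filter $L$ by the number of generators in a product. The associated
graded algebra has the same growth function and is generated in degree one.
So in studying $\gamma_L$ we may assume that
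\begin{equation}\label{gr}
 L=\bigoplus_{i\geq 1}L_i,\qquad L_{i+1}=[L_1,L_i],\qquad
 \gamma_L(n)=\sum_{i\leq n}\dim L_i .
\end{equation}
If $L$ is infinite dimensional, then all $L_i$ are nonzero.

If \eqref{adm} holds for some $C$, it holds for every larger $C$.

\begin{lemma}\label{inv}
A function equivalent to an admissible function is admissible.
\end{lemma}

\begin{proof}
Let $f$ satisfy \eqref{adm}, and let $g\sim f$ with a constant $D\geq 2$. Put
$\beta=g(CD^2n)-g(n)$. Then
$$\beta\geq f(CDn)-f(Dn)\geq Dn\geq 2.$$
For $m\geq n$ we have $g(m)\leq f(Dm)$ and $f(Dn)\leq g(D^2n)$. Hence
\begin{align*}
 g(m)-g(n)&\leq \bigl(f(Dm)-f(Dn)\bigr)+\bigl(g(D^2n)-g(n)\bigr)\\
 &\leq \beta^{Cm/n}+\beta\leq\beta^{(C+1)m/n}.
\end{align*}
So $g$ satisfies \eqref{adm} with the constant $CD^2$.
\end{proof}

\begin{example}\label{thin}
Let $L$ have the basis $x,y_0,y_1,\ldots$ with $[x,y_i]=y_{i+1}$ and
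$[y_i,y_j]=0$. Then $\gamma_L(n)=n+1$, while the enveloping algebra grows like
the number of partitions \cite{Sm}. Thus the obvious estimate
$\dim L_{2n}\leq \dim U(L)_n\cdot\dim L_n$ appears to allow a Lie algebra to
grow linearly up to degree $n$ and to reach dimension $\exp\sqrt n$ in degree
$2n$.
\end{example}

\begin{example}
Such jumps are not admissible. Put $n_i=i!$ and
$$f(n)=n+\sum_{2n_i\leq n}2^{\lfloor\sqrt{n_i}\rfloor}.$$
Fix $C$, and take $m=2n_i$ and $n=\lfloor n_i/C\rfloor$ with $i$ large. Then
$f(Cn)-f(n)\leq n_i$ and $m/n\leq 4C$. The right hand side of the second
inequality in \eqref{adm} is at most $n_i^{4C^2}$, and the left hand side is at
least $2^{\lfloor\sqrt{n_i}\rfloor}$. So the inequality fails.
\end{example}

\section{Hard monomials}

Let $L$ be a finitely generated colour Lie superalgebra graded as in
\eqref{gr}. Fix $n\geq 1$, and put
$$N=\bigoplus_{i>n}L_i,\qquad M=N/[N,N].$$
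The algebra $L$ acts on $M$, and $N$ acts trivially. Choose a homogeneous basis
$e_1,\ldots ,e_r$ of $L_1\oplus\cdots\oplus L_n$ and a basis $v_1,\ldots ,v_q$
of $L_{n+1}$.

A \emph{monomial} is a formal expression
$$e^\alpha v_s=e_1^{\alpha_1}\cdots e_r^{\alpha_r}v_s,
\qquad \alpha\in\mathbb Z_{\geq 0}^r .$$
Its \emph{value} in $N$ is
$(\mathrm{ad}\,e_1)^{\alpha_1}\cdots(\mathrm{ad}\,e_r)^{\alpha_r}v_s$, and its
value in $M$ is the image of this element. We write
$$|\alpha|=\sum\alpha_i,\qquad \deg\alpha=\sum\alpha_i\deg e_i .$$
The \emph{degree} of the monomial is $n+1+\deg\alpha$. Let $\varepsilon_i$ be
the $i$th unit vector.

We compare monomials first by $|\alpha|$, then by $s$, and then
lexicographically by $\alpha$. This is a well-ordering, and it is preserved
when the same $\varepsilon_i$ is added to both exponents.

\begin{definition}
A monomial is \emph{hard} if its value in $M$ is not a linear combination of
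the values of lesser monomials. A hard monomial is \emph{short} if its degree
is at most $3n+1$.
\end{definition}

\begin{lemma}\label{str}
Let $\alpha=\varepsilon_{i_1}+\cdots+\varepsilon_{i_t}$. In $M$ we have
$$e_{i_1}\cdots e_{i_t}v_s=\lambda\,e^\alpha v_s+
\sum_{|\beta|<t}\lambda_\beta\,e^\beta v_s,\qquad \lambda\neq 0 .$$
The values of the hard monomials form a basis of $M$.
\end{lemma}

\begin{proof}
By \eqref{jac}, the operator $e_ie_j-p_{e_ie_j}e_je_i$ on $M$ is the action of
$[e_i,e_j]$. Modulo $N$ this bracket is a linear combination of
$e_1,\ldots ,e_r$. So a transposition of adjacent factors multiplies the product
by a nonzero scalar, up to products with fewer factors. The formula follows by
induction on $t$.

By \eqref{gr}, the module $M$ is generated by $v_1,\ldots ,v_q$. Hence the
monomials span $M$. By induction along the well-ordering, the hard monomials
span it as well. They are independent, because the greatest monomial in a
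linear relation is not hard.
\end{proof}

\begin{lemma}\label{her}
If $e^\alpha v_s$ is hard and $0\leq\alpha'_i\leq\alpha_i$ for all $i$, then
$e^{\alpha'}v_s$ is hard.
\end{lemma}

\begin{proof}
It suffices to show that if $e^\beta v_s$ is not hard, then
$e^{\beta+\varepsilon_i}v_s$ is not hard. Write
$$e^\beta v_s=\sum\mu_{\delta,t}\,e^{\delta}v_t$$
in $M$, with all monomials on the right less than $e^\beta v_s$. In particular
$|\delta|\leq|\beta|$. Apply $e_i$ and use Lemma \ref{str}. We find that a
nonzero multiple of $e^{\beta+\varepsilon_i}v_s$ is a linear combination of the
monomials $e^{\delta+\varepsilon_i}v_t$ and of monomials with at most $|\beta|$
factors $e_j$. All of these are less than $e^{\beta+\varepsilon_i}v_s$.
\end{proof}

\begin{lemma}\label{cut}
Let $e^\alpha v_s$ be a hard monomial of degree $d$. There is a decomposition
$\alpha=\alpha^1+\cdots+\alpha^t$ with $1\leq t\leq d/(n+1)$ such that all
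$e^{\alpha^i}v_s$ are short hard monomials.
\end{lemma}

\begin{proof}
Read the factors of $e^\alpha$ from left to right, and close a group of factors
as soon as its degree exceeds $n$. Each factor has degree at most $n$, so each
closed group has degree between $n+1$ and $2n$. The remaining factors, possibly
none, form a last group of degree at most $n$.

Let $\alpha^1,\ldots ,\alpha^t$ be the exponents of these groups. Then
$(t-1)(n+1)\leq\deg\alpha=d-(n+1)$, which is the required bound on $t$. Each
$e^{\alpha^i}v_s$ has degree at most $3n+1$, and it is hard by Lemma \ref{her}.
\end{proof}

We now regard the hard monomials as the letters of a new alphabet, and count
brackets by counting words in this alphabet.

\begin{theorem}\label{upper}
Let $\gamma$ be the growth function of a finitely generated Lie algebra, or
colour Lie superalgebra. For all $m\geq n\geq 1$,
\begin{equation}\label{ineq}
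 \gamma(m)-\gamma(n)\leq
 \bigl(2\gamma(3n+1)-2\gamma(n)\bigr)^{m/(n+1)} .
\end{equation}
\end{theorem}

\begin{proof}
We may assume \eqref{gr}. Put $b=\gamma(3n+1)-\gamma(n)$. If $b=0$, then
$L_{n+1}=0$ and the left hand side is zero. Let $b\geq 1$. By Lemma \ref{str}
there are at most $b$ short hard monomials.

The values of the hard monomials span $N$ modulo $[N,N]$. By induction on the
degree, they generate $N$. Therefore $L_{n+1}\oplus\cdots\oplus L_m$ is spanned
by the brackets $[h_1,[h_2,[\ldots ,h_l]]]$ in which the $h_i$ are hard
monomials of total degree at most $m$.

In the word $h_1h_2\cdots h_l$, replace each $h_i$ by the sequence of short
hard monomials given by Lemma \ref{cut}. We get a word of length
$t\leq T=\lfloor m/(n+1)\rfloor$ in the short hard monomials, divided into $l$
nonempty segments. This divided word determines the bracket, since $h_i$ is
recovered by adding the exponents in the $i$th segment. A word of length $t$
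can be divided in $2^{t-1}$ ways. Consequently
$$\gamma(m)-\gamma(n)\leq\sum_{t=1}^T2^{t-1}b^t\leq(2b)^T.$$
\end{proof}

\begin{corollary}\label{nec}
Suppose that a strictly increasing function $\gamma$ satisfies \eqref{ineq}.
Then for all $m\geq n\geq 1$,
\begin{equation}\label{four}
 \gamma(m)-\gamma(n)\leq\bigl(\gamma(4n)-\gamma(n)\bigr)^{2m/n},
\end{equation}
and $\gamma$ is admissible. In particular, the growth function of an infinite
dimensional finitely generated colour Lie superalgebra is admissible.
\end{corollary}

\begin{proof}
Put $\beta=\gamma(4n)-\gamma(n)$. Then $\beta\geq 3n$ and
$2\gamma(3n+1)-2\gamma(n)\leq 2\beta\leq\beta^2$. This gives \eqref{four}, and
hence \eqref{adm} with $C=4$.
\end{proof}

\section{Lie algebras defined by words}

Let $\W_0$ be the set of words in $x,y$ that contain $y$ at most once. By a
\emph{language} we mean a set $\W\supseteq\W_0$ of words in $x,y$ that contains
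all subwords of its elements. Here a subword consists of consecutive letters.

Let $A(\W)$ be the quotient of $\kk\langle x,y\rangle$ by the span of the words
outside $\W$. Let $\g(\W)$ be the Lie subalgebra of $A(\W)$ generated by $x$
and $y$. The left module
$$V(\W)=A(\W)/A(\W)x$$
is generated by the image $v$ of $1$. It has the basis $uv$, where $u$ runs
over the words of $\W$ that do not end with $x$. We regard $V(\W)$ as an abelian
Lie algebra and form the semidirect product
$$L(\W)=\g(\W)\ltimes V(\W).$$
This Lie algebra is generated by $x,y,v$. It is graded, with the three
generators in degree one, and it is also graded by the degree in $y$.

An inclusion $\W\subseteq\W'$ gives graded epimorphisms $A(\W')\to A(\W)$ and
$L(\W')\to L(\W)$. If the two languages have the same words of length at most
$n$, these maps are bijective in degrees at most $n$.

Let $R$ stand for either $L$ or $A$. The part of $R(\W)$ of degree at most one
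in $y$ does not depend on $\W$. For $R=L$ it has the basis
$$x,\quad (\mathrm{ad}\,x)^iy,\quad v,\quad x^iyv\qquad(i\geq 0),$$
and for $R=A$ it has the basis $\W_0$. Its dimension in degrees at most $n$ is
\begin{equation}\label{base}
 \theta_L(n)=2n+1,\qquad \theta_A(n)=(n+1)(n+2)/2,
\end{equation}
respectively. The difference between the two cases lies here. The words
$x^iyx^j$ form a two parameter family, whereas the commutators
$(\mathrm{ad}\,x)^iy$, as in Example \ref{thin}, depend on one parameter.

\begin{definition}
Let $\W\setminus\W_0$ be finite. The \emph{excess} $E(\W)$ is the dimension of
the part of $R(\W)$ of degree at least two in $y$.
\end{definition}

If the words of $\W\setminus\W_0$ have length at most $l$, this part lies in
degrees at most $l+1$.

\begin{lemma}\label{step}
Let $\W$ and $\W'=\W\cup\{u\}$ be languages with finitely many words outside
$\W_0$, and let $u\notin\W$. Then
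$$0\leq E(\W')-E(\W)\leq 2 .$$
If $u$ ends with $y$, then $E(\W')-E(\W)\geq 1$.
\end{lemma}

\begin{proof}
The kernel of $A(\W')\to A(\W)$ is $\kk u$, and $u$ has degree at least two in
$y$. This settles the case $R=A$. The kernel of $\g(\W')\to\g(\W)$ is contained
in $\kk u$. The kernel of $V(\W')\to V(\W)$ is one dimensional if $u$ ends with
$y$, and is zero otherwise. This settles the case $R=L$.
\end{proof}

Given finitely many words, we can adjoin all their subwords to a language one
at a time, in order of increasing length. Every intermediate set is then a
language, so Lemma \ref{step} applies at each step.

\section{Realisation of admissible functions}

Throughout this section $f$ is an admissible function, and $R$ is one of $L$,
$A$. We may assume that $C=2^c$ in \eqref{adm}, with $c\geq 1$. For $j\geq 1$
put
$$f_j=f(2^j),\qquad \beta_j=f_{j+c}-f_j\geq 2^j,\qquad
\omega_j=\min_{1\leq i\leq j}\beta_i^{\,2^{j-i}} .$$
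Then $2\leq\omega_j\leq\beta_j$ and $\omega_{j+1}\leq\omega_j^2$. For
$1\leq i\leq j$, condition \eqref{adm} gives
$$f_{j+1}-f_j\leq f_{j+1}-f_i\leq\beta_i^{\,C2^{j+1-i}},$$
so that $f_{j+1}-f_j\leq\omega_j^{2C}$.

Fix an integer $P\geq 2(8+c)$ with $\omega_1\leq 2^P$, and put
$$w_j=\lceil\omega_j^{1/P}\rceil,\qquad k=2CP .$$
We then have
\begin{equation}\label{w}
 w_1=2,\qquad w_{j+1}\leq w_j^2,\qquad w_j^k\geq f_{j+1}-f_j .
\end{equation}
We call $j$ \emph{thin} if $w_j\leq 2^j$, and \emph{thick} otherwise. The index
$1$ is thin.

For each $j\geq 1$ we choose a set $B_j$ of exactly $w_j$ words of length
$2^{j+1}$, called \emph{blocks}.
\begin{itemize}
\item If $j$ is thin, we choose them among the $2^j$ words
$$x^ayx^b,\qquad a+b+1=2^{j+1},\quad a,b\geq 2^{j-1}.$$
\item If $j$ is thick, we choose them among the $w_{j-1}^2$ products of two
blocks from $B_{j-1}$. This is possible by \eqref{w}.
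\end{itemize}
Every block contains the letter $y$. We write $B_j^t$ for the set of products
of $t$ blocks from $B_j$. It has $w_j^t$ elements.

\begin{lemma}\label{cost}
If $j+1$ is thick, then the words of $B_j^2$ have at most $\beta_j/(2c)$
nonempty subwords in total.
\end{lemma}

\begin{proof}
These words have length $2^{j+2}$, so the number in question is at most
$4^{j+2}w_j^2$. Since $4\leq 2^{j+1}<w_{j+1}\leq w_j^2$, we have $w_j\geq 3$ and
$$2\cdot 4^{j+2}w_j^2\leq 8w_j^6\leq w_j^8 .$$
On the other hand, $w_j-1\geq\sqrt{w_j}$. Therefore
$$\beta_j\geq\omega_j>(w_j-1)^P\geq w_j^{P/2}\geq w_j^{8+c}\geq c\,w_j^8 .$$
\end{proof}

We now construct languages $\W_0\subseteq\W_1\subseteq\cdots$. The language
$\W_j$ is obtained from $\W_{j-1}$ in two stages.
\begin{itemize}
\item[(a)] If $j+1$ is thick, adjoin all subwords of the words of $B_j^2$.
\item[(b)] Adjoin the missing subwords of the words of $B_j^k$ one at a time,
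in order of increasing length, for as long as the excess is less than
$f_{j+1}-f_1$ and such subwords remain.
\end{itemize}
Stage (a) prepares the later steps. Stage (b) adjusts the dimension. Put
$E_j=E(\W_j)$, so that $E_0=0$.

\begin{lemma}\label{len}
Every word $u\in\W_j\setminus\W_{j-1}$ satisfies $2^j<|u|\leq k2^{j+1}$.
\end{lemma}

\begin{proof}
Such a word is a subword of a product of at most $k$ blocks from $B_j$. This
gives the upper bound. For the lower bound, let $u$ be a subword of a product
of blocks from $B_j$ with $|u|\leq 2^j$. We show that $u\in\W_{j-1}$.

If $j$ is thin, any two letters $y$ in the product are separated by at least
$2^j$ letters $x$. Hence $u\in\W_0$.

If $j$ is thick, the product is also a product of blocks from $B_{j-1}$, and
these have length $2^j$. Hence $u$ is a subword of a word from $B_{j-1}^2$. All
such subwords were put into $\W_{j-1}$ at stage (a).
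\end{proof}

\begin{lemma}\label{exc}
For all $j\geq 0$ we have $f_{j+1}-f_1\leq E_j\leq f_{j+c}$.
\end{lemma}

\begin{proof}
Both inequalities hold for $j=0$. We prove the first by induction on $j$.

Delete the final run of letters $x$ from each word of $B_j^k$. The words of
$B_j^k$ have equal length, so we get $w_j^k$ distinct words. Each ends with $y$,
contains $y$ at least twice, and has length greater than
$(k-1)2^{j+1}\geq k2^j$. By Lemma \ref{len}, none of them belongs to $\W_{j-1}$.
If stage (b) exhausts all the subwords, then Lemma \ref{step} and \eqref{w} give
$$E_j\geq E_{j-1}+w_j^k\geq(f_j-f_1)+(f_{j+1}-f_j)=f_{j+1}-f_1 .$$
If it stops earlier, the same inequality holds by the stopping rule.

We turn to the second inequality. By Lemmas \ref{step} and \ref{cost}, stage
(a) raises the excess by at most $\beta_j/c$. If stage (b) adjoins any word,
it ends with excess at most $f_{j+1}-f_1+1\leq f_{j+1}$, since one word adds at
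most $2$. Thus
$$E_j\leq\max\{f_{j+1},\ E_{j-1}+\beta_j/c\}.$$
As $E_0\leq f_1$, it follows that for some $i$ with $0\leq i\leq j$,
$$E_j\leq f_{i+1}+\frac1c\sum_{t=i+1}^j\beta_t .$$
Finally,
$$\sum_{t=i+1}^j\beta_t=\sum_{s=0}^{c-1}(f_{j+1+s}-f_{i+1+s})
\leq c\,(f_{j+c}-f_{i+1}),$$
and so $E_j\leq f_{j+c}$.
\end{proof}

\begin{theorem}\label{real}
Let $f$ be admissible. There is a three-generated graded Lie algebra whose
growth function is equivalent to $f$. There is also a two-generated monomial
algebra whose growth function is equivalent to $f(n)+n^2$.
\end{theorem}

\begin{proof}
Let $\W=\bigcup_j\W_j$, let $\gamma$ be the growth function of $R(\W)$, and let
$\theta=\theta_R$ be as in \eqref{base}. Given $n$, choose $j\geq 0$ with
$2^j\leq n<2^{j+1}$.

By Lemma \ref{len}, the languages $\W$ and $\W_j$ have the same words of length
at most $n$. By Lemma \ref{exc},
\begin{equation}\label{up}
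 \gamma(n)\leq\theta(n)+E_j\leq\theta(n)+f(Cn).
\end{equation}
Put $D=2k+1+f_1$. The part of $R(\W_j)$ counted by $E_j$ lies in degrees at
most $k2^{j+1}+1\leq Dn$, and $R(\W_j)$ is a graded quotient of $R(\W)$. Using
Lemma \ref{exc} again, we get
\begin{equation}\label{low}
 \gamma(Dn)\geq\theta(Dn)+E_j\geq\theta(Dn)+f(n)-f_1 .
\end{equation}

Let $R=L$. Then $\theta(Dn)\geq f_1$, so \eqref{low} gives
$f(n)\leq\gamma(Dn)$. By \eqref{up} and the first inequality in \eqref{adm},
$$\gamma(n)\leq 3n+f(Cn)\leq 3Cn+f(3Cn)\leq f(3C^2n).$$
Thus $\gamma\sim f$.

Let $R=A$, and put $g(n)=f(n)+n^2$. Then $\theta(Dn)\geq n^2+f_1$, so
$g(n)\leq\gamma(Dn)$. Also $\gamma(n)\leq 3n^2+f(Cn)\leq g(Cn)$. Thus
$\gamma\sim g$.
\end{proof}

\section{Description of the growth functions}

\begin{theorem}\label{main}
Let $\kk$ be any field. The following conditions on a nondecreasing function
$f$ are equivalent.
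\begin{enumerate}
\item $f$ is equivalent to the growth function of an infinite dimensional
finitely generated Lie algebra over $\kk$.
\item $f$ is equivalent to the growth function of an infinite dimensional
finitely generated colour Lie superalgebra over $\kk$.
\item There is an integer $C\geq 2$ such that for all $m\geq n\geq 1$,
$$n\leq f(Cn)-f(n),\qquad
f(m)-f(n)\leq\bigl(f(Cn)-f(n)\bigr)^{Cm/n}.$$
\end{enumerate}
When these conditions hold, the Lie algebra in $(1)$ can be chosen graded and
generated by three elements.
\end{theorem}

\begin{proof}
Clearly (1) implies (2). By Corollary \ref{nec} and Lemma \ref{inv}, (2)
implies (3). By Theorem \ref{real}, (3) implies (1) and the last assertion.
\end{proof}

Finite dimensional algebras have eventually constant growth functions, so the
description is complete. It does not depend on the ground field. The next
result shows that Bergman's gap accounts for the whole difference between the
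Lie and the associative cases.

\begin{theorem}\label{comp}
Let all algebras be finitely generated and infinite dimensional.
\begin{enumerate}
\item The growth function of every associative algebra is equivalent to that
of a Lie algebra.
\item For every Lie algebra $L$, the function $\gamma_L(n)+n^2$ is equivalent
to the growth function of an associative algebra.
\item The function $\gamma_L$ itself is equivalent to the growth function of an
associative algebra if and only if $\gamma_L\sim n$ or
$\gamma_L\sim\gamma_L+n^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $\gamma$ be the growth function of an associative algebra. It is
strictly increasing. Order the words by length and then lexicographically, and
call a word normal if it is not a linear combination of lesser words. Then
$\gamma(n)$ counts the normal words of length at most $n$, and subwords of
normal words are normal.

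A normal word whose length lies in $(n,m]$ is a product of at most $m/(n+1)$
normal words with lengths in $(n,2n+1]$. There are at most
$b=\gamma(3n+1)-\gamma(n)$ words of the latter kind. So $\gamma$ satisfies
\eqref{ineq}, and Corollary \ref{nec} and Theorem \ref{main} apply.

(2) This follows from Corollary \ref{nec} and Theorem \ref{real}.

(3) The condition is sufficient by (2) and the example of $\kk[x]$. Conversely,
let $\gamma_L\sim\gamma$, where $\gamma$ is the growth function of an
associative algebra. Bergman's gap theorem \cite[Ch.~2]{KL} says that the
increments $\gamma(n)-\gamma(n-1)$ are either bounded, or greater than $n$ for
all $n\geq 1$. In the first case $\gamma\sim n$. In the second case
$\gamma(n)+n^2\leq\gamma(2n)$, and therefore
$\gamma_L+n^2\sim\gamma+n^2\sim\gamma\sim\gamma_L$.
\end{proof}

\section{Conclusion}

Recall that $f$ is \emph{submultiplicative} if $f(m+n)\leq f(m)f(n)$ for all
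$m,n$. Growth functions of associative algebras have this property for a
trivial reason. Those of Lie algebras have it up to equivalence.

\begin{corollary}\label{sub}
Let $\gamma$ be the growth function of an infinite dimensional finitely
generated Lie algebra. There is a nondecreasing submultiplicative function $g$
such that $\gamma(m)\leq g(m)\leq\gamma(8m)$ for all $m$.
\end{corollary}

\begin{proof}
By \eqref{four}, for $m\geq n$ we have
$$\gamma(m)\leq\gamma(n)+\bigl(\gamma(4n)-\gamma(n)\bigr)^{2m/n}
\leq\gamma(4n)^{2m/n}.$$
Let $g(m)$ be the least value of $\prod_i\gamma(4n_i)$ over all finite
sequences of positive integers with $\sum n_i\geq 2m$. This function is
nondecreasing and submultiplicative, and $g(m)\leq\gamma(8m)$.

If some $n_i\geq m$, the product is at least $\gamma(m)$. Otherwise
$\gamma(4n_i)\geq\gamma(m)^{n_i/(2m)}$ for each $i$, and again the product is at
least $\gamma(m)$.
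\end{proof}

Under the coarse equivalence the answer becomes particularly simple.

\begin{corollary}\label{coarse}
Up to coarse equivalence, the growth functions of infinite dimensional finitely
generated Lie algebras are exactly the nondecreasing submultiplicative
functions $f$ with $f(n)\geq n$.
\end{corollary}

\begin{proof}
One inclusion is Corollary \ref{sub}. For the other, given $f$, put
$$g(n)=f(n)+\sum_{i\leq n}\bigl\lceil\sqrt{f(i)/i}\,\bigr\rceil .$$
The sum is at most $n+2\sqrt{nf(n)}\leq 3f(n)$, so $f\leq g\leq 4f$.

Let $\beta=g(6n)-g(n)$. Each of the $3n$ terms with $n<i\leq 4n$ is at least
$\max\{1,\sqrt{f(n)/(4n)}\}$. Hence $\beta\geq 3n$ and $\beta^2\geq f(n)$. For
$m\geq n$, submultiplicativity gives
$$g(m)\leq 4f(m)\leq 4f(n)^{2m/n}\leq\beta^{2+4m/n}\leq\beta^{6m/n}.$$
Thus $g$ is admissible, and Theorem \ref{main} applies to it.
\end{proof}

For polynomially bounded functions the second inequality in \eqref{adm} is no
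restriction.

\begin{corollary}
A polynomially bounded nondecreasing function $f$ is equivalent to the growth
function of an infinite dimensional finitely generated Lie algebra if and only
if there is $C$ such that $f(Cn)-f(n)\geq n$ for all $n$.
\end{corollary}

\begin{proof}
The condition is necessary by Theorem \ref{main}. Conversely, choose $K$ such
that $f(m)\leq(2m)^K$ for all $m$. Enlarging $C$, we may assume that $C\geq 2K$
and that $\beta=f(Cn)-f(n)\geq 2n$ for all $n$. For $m\geq n$ we get
$$f(m)\leq(2n)^K(m/n)^K\leq\beta^K2^{Km/n}\leq\beta^{2Km/n}.$$
So $f$ is admissible.
\end{proof}

For a Lie algebra, $\gamma_L(n)$ is the number of hard standard words of length
at most $n$ \cite{Sh,LR}. Theorem \ref{main} therefore describes how these words
can be distributed by length. The same question makes sense for the hard
super-letters of any quantum enveloping algebra of \cite{Kh2}. Our proof of
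\eqref{ineq} uses the relation $p_{ab}p_{ba}=1$, through the Jacobi identity
\eqref{jac}. We do not know whether a similar inequality holds for the number
of hard super-letters when the quantification parameters are arbitrary.

\end{document}
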